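\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{oldtheorem}{Theorem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\MA}{\operatorname{MA}}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\ijbar}{{i\overline j}}

\title{Liouville Theorem and Interior Regularity for Convex Solutions of the Complex Monge-Amp\`ere Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $u$ be a convex function on $\C^n$ with $\det(u_{\ijbar})=1$. We show that $u$ is a quadratic polynomial, with no assumption on its growth, its smoothness or the completeness of its metric. We also show that a convex solution with positive H\"older right-hand side is classical exactly off the complex discs on which it is affine.
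\end{abstract}

\section{Introduction}

Let $\Omega\subset\C^n$ be a convex domain. We study convex functions $u$ which solve
\begin{align}\label{eq:MA}
\det(u_{\ijbar})=f\quad\text{in }\Omega,\qquad 0<\lambda\le f\le\Lambda,
\end{align}
in the weak sense of Bedford and Taylor \cite{BT76}. Convex solutions occur in geometry. Hu and Sheng \cite{HS26} proved that the K\"ahler-Einstein potential of a smooth bounded strictly convex domain, which solves $\det(u_{\ijbar})=e^{(n+1)u}$, is strictly convex. Related convexity properties are established in \cite{CHS26} and \cite{CLM26}. Here we ask what convexity gives in return.

When $u$ depends only on $\Re z$, (\ref{eq:MA}) is the real Monge-Amp\`ere equation, and the answer is classical:

\begin{oldtheorem}[J\"orgens \cite{J54}, Calabi \cite{Cal58}, Pogorelov \cite{P72}]
Every smooth convex solution of $\det D^2u=1$ on $\R^n$ is a quadratic polynomial.
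\end{oldtheorem}

The local counterpart is Caffarelli's theory \cite{C90a,C90b,C91}: strictly convex solutions are $C^{1,\sigma}$, and they are $C^{2,\alpha}$ when the right-hand side is $C^\alpha$.

Plurisubharmonic solutions of $\det(u_{\ijbar})=1$ behave differently. The function $|z|^2+\Re z_1^3$ is an entire solution. The Taub-NUT metric gives an entire solution on $\C^2$ whose metric is complete and not flat \cite{L91}. B\l ocki's solution $2(1+|z_1|^2)|z_2|$ is not even $C^1$ \cite{B99}. We prove that convexity restores the real picture.

\begin{theorem}\label{thm:Liouville}
Let $u:\C^n\to\R$ be a convex solution of $\det(u_{\ijbar})=1$. Then $u$ is a quadratic polynomial.
\end{theorem}

This contains the real theorem, which the proof does not use. In the notation $A=(u_{\ijbar})$, $B=(u_{ij})$ of \cite{HS26}, it says that the inequality $A-B\overline{A^{-1}}\,\overline B\ge0$ forces $A$ and $B$ to be constant for a smooth entire solution.

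For the local result, let $\Sigma$ be the set of $x\in\Omega$ such that $u$ is affine on some complex disc $\{x+\tau\xi:|\tau|<1\}\subset\Omega$ with $\xi\ne0$.

\begin{theorem}\label{thm:regularity}
Let $u$ be a convex solution of (\ref{eq:MA}).
\begin{enumerate}
\item[(i)] $\Sigma$ is closed in $\Omega$ and has measure zero, and $u$ has no second order Taylor expansion at any point of $\Sigma$.
\item[(ii)] $u\in C^{1,\sigma}_{\rm loc}(\Omega\setminus\Sigma)$, where $\sigma>0$ depends only on $n$ and $\Lambda/\lambda$.
\item[(iii)] If $f\in C^\alpha_{\rm loc}(\Omega)$ with $0<\alpha<1$, then $u\in C^{2,\alpha}_{\rm loc}(\Omega\setminus\Sigma)$.
\item[(iv)] If $u$ is affine on an open piece of a complex $k$-plane, then $k<n/2$. The set $\Sigma$ is empty if $n\le2$, if $u$ is strictly convex, or if $\Omega$ is bounded and $u\in C(\overline\Omega)$ has affine boundary values.
\end{enumerate}
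\end{theorem}

By (ii), (iii) and Schauder theory, a convex solution of $\det(u_{\ijbar})=F(z,u,Du)$ with $F$ smooth and positive is smooth off $\Sigma$. In $\C^2$ it is therefore smooth everywhere. The bound $k<n/2$ is sharp, as one sees by regarding the real examples of \cite{C93} as functions of $\Re z$.

Both theorems come from an affine invariant estimate. Let $x\in\Omega$, let $p$ be any subgradient of $u$ at $x$, and put $u_x(\xi)=u(x+\xi)-u(x)-p(\xi)$. The section of height $h>0$ and the \emph{balanced section} are
\begin{align}
S_h(x)=\{\xi: x+\xi\in\Omega,\ u_x(\xi)<h\},\qquad I_h(x)=\bigcap_{\theta\in\R}e^{i\theta}S_h(x).
\end{align}

\begin{theorem}\label{thm:estimate}
There are constants $R_1$ and $C$, depending only on $n$, with the following property. Let $u$ be a convex solution of $\det(u_{\ijbar})=1$ in $\Omega$. If $I_h(x)$ is bounded and $x+R_1I_h(x)\subset\Omega$, then $u$ is smooth near $x$ and
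\begin{align}\label{eq:estimate}
C^{-1}h\le u_{\ijbar}(x)\xi^i\overline{\xi^j}\le Ch\qquad\text{for all }\xi\in\partial I_h(x).
\end{align}
\end{theorem}

Earlier Liouville theorems for $\det(u_{\ijbar})=1$ prescribe the behaviour at infinity. Riebesehl and Schulz \cite{RS84} assume that $u_{\ijbar}$ is bounded. Y.~Wang \cite{W13} assumes that $u$ differs from a quadratic polynomial by $o(|z|^2)$. Li and Sheng \cite{LS21} assume two-sided quadratic growth and completeness of the metric. Local regularity is known when $u\in W^{2,q}$ with $q>n(n-1)$ \cite{BD11}, when $\Delta u$ is bounded \cite{W12}, or when $u$ is close to $|z|^2$ \cite{S07,CX23}. We know of no earlier result in general dimension that assumes convexity alone.

One might hope to quote the real theory, but there are two obstacles. First, only complex affine maps preserve (\ref{eq:MA}), and they cannot make the sections round. For the solution $2\sum_j(\Re z_j)^2$ every section has infinite volume and the real Hessian is degenerate. Second, the Dirichlet problem need not preserve convexity, so it does not supply smooth convex approximations.

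We deal with the first obstacle by normalizing $I_h(x)$ instead of $S_h(x)$, and by cutting off the long directions of $S_h(x)$ with a pluriharmonic function. We deal with the second by using only the comparison principle. Several ingredients are borrowed. The normalization by half-planes is of the kind introduced by Frankel \cite{F89}. The barrier of Lemma \ref{lem:shrink} and the blow-up scheme are modelled on \cite{C90a,C90b,C91}. Lemma \ref{lem:density} is a pluripotential form of the critical density estimate of Caffarelli and Guti\'errez \cite{CG97}. Sections corrected by pluriharmonic polynomials appear, for solutions near $|z|^2$, in \cite{CX23}.

\section{Proof of the Main Theorem}

We write $\MA(v)$ for the Monge-Amp\`ere measure of a continuous plurisubharmonic (psh) function, normalized to equal $\det(v_{\ijbar})$ times Lebesgue measure when $v$ is smooth. We identify an absolutely continuous measure with its density. Adding a pluriharmonic function does not change $\MA(v)$, and passing to $h^{-1}v(x+T\zeta)$ multiplies the density by $h^{-n}|\det T|^2$. We use the following facts from \cite{BT76}. The estimate in (P3) is from \cite{CP92}.

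\begin{enumerate}
\item[(P1)] Let $D$ be bounded and open, and let $v_1,v_2\in C(\overline D)$ be psh in $D$. If $\MA(v_1)\ge\MA(v_2)$ in $D$ and $v_1\le v_2$ on $\partial D$, then $v_1\le v_2$ in $D$.
\item[(P2)] $\MA$ is weakly continuous under locally uniform convergence. If $\MA(v_k)\ge g_k^n$ with $g_k\ge0$ continuous, $k=1,2$, then $\MA(v_1+v_2)\ge(g_1+g_2)^n$.
\item[(P3)] On a ball, the problem $\MA(\phi)=g$ with continuous $g\ge0$ and continuous boundary values has a continuous psh solution. For zero boundary values, $\|\phi\|_{L^\infty}\le C\|g\|_{L^2}^{1/n}$, where $C$ depends on $n$ and the radius.
\end{enumerate}

Throughout, $B_r$ is the ball of radius $r$ about $0$, $\D^n$ is the unit polydisc, and $\rho=n^{-1/2}$. A positive constant is \emph{universal} if it depends only on $n$ and $\Lambda/\lambda$. The letters $c$ and $C$ denote such constants.

Subsections \ref{sec:normalize} and \ref{sec:shrink} describe the volume and the diameter of the balanced sections for any $f$ as in (\ref{eq:MA}). Subsection \ref{sec:density} proves a density estimate for constant $f$. Subsection \ref{sec:conclude} applies it to second differences of the solution and proves Theorems \ref{thm:estimate} and \ref{thm:Liouville}.

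\subsection{Normalizing the Balanced Sections}\label{sec:normalize}

Put $r_0=2+128n^2$ and $R_0=2nr_0$. We call $(x,h)$ \emph{$R$-admissible} if $I_h(x)$ is bounded and $x+RI_h(x)\subset\Omega$. \emph{Admissible} means $R_0$-admissible. If $(x,h)$ is $R$-admissible, so is $(x,th)$ for $0<t\le1$. Convexity gives $I_{2h}(x)\subset2I_h(x)$, so $(x,2h)$ is then $R/2$-admissible.

If $\Omega=\C^n$, every pair is $R$-admissible for every $R$. Indeed, an unbounded $I_h(x)$ would contain a complex line. The convex function $u_x$ would be bounded on that line, hence constant on every parallel line, and $\MA(u)$ would vanish.

Let $(x,h)$ be $R$-admissible with $R\ge R_0$. Lemma \ref{lem:frame} gives $T\in GL(n,\C)$, which we call a \emph{frame}, with
\begin{align}\label{eq:frame}
B_\rho\subset T^{-1}I_h(x)\subset\D^n,\qquad T^{-1}S_h(x)\subset\{\Re\zeta_j<1\text{ for all }j\}.
\end{align}
The \emph{normalized function} $w(\zeta)=h^{-1}u_x(T\zeta)$ is defined on the convex domain $T^{-1}(\Omega-x)\supset B_{R\rho}$. It satisfies
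\begin{align}\label{eq:normalized}
w\ge0=w(0),\qquad w<1\text{ on }B_\rho,\qquad w\ge1\text{ wherever }\max_j\Re\zeta_j\ge1.
\end{align}

The set $\{w<1\}$ may still be very long. To cut it off, define
\begin{align}
Q=\{\Re\zeta_j<1,\ |\zeta_j|<r_0\text{ for all }j\},\qquad
\chi(\zeta)=\frac1{8n}\sum_{j=1}^n\Re\sqrt{2-\zeta_j},
\end{align}
with the principal square root. Then $\D^n\subset Q$ and $\overline Q\subset B_{R_0\rho}$. The function $\chi$ is positive and pluriharmonic near $\overline Q$, and $\chi<1/4$ on $\D^n$. Since $\Re\sqrt a\ge\sqrt{|a|/2}$ for $\Re a\ge0$, we have $\chi\ge1$ at the points of $\overline Q$ where some $|\zeta_j|$ equals $r_0$. So $\psi=w+\chi$ satisfies
\begin{align}\label{eq:psi}
\MA(\psi)=\MA(w),\qquad \psi>0\text{ on }\overline Q,\qquad \psi(0)<\tfrac14,\qquad \psi\ge1\text{ on }\partial Q.
\end{align}

\begin{lemma}\label{lem:volume}
If $(x,h)$ is admissible, then $c\le\MA(w)\le C$. Moreover, $|\det T|^2$ and the volume of $I_h(x)$ both lie between $ch^n/\lambda$ and $Ch^n/\lambda$.
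\end{lemma}

\begin{proof}
Let $\mu=h^{-n}|\det T|^2$, so that $\lambda\mu\le\MA(w)\le\Lambda\mu$. By (P1),
\begin{align*}
w\le1+(\lambda\mu)^{1/n}(|\zeta|^2-\rho^2)\ \text{ in }B_\rho,\qquad
\psi\ge1+(\Lambda\mu)^{1/n}(|\zeta|^2-nr_0^2)\ \text{ in }Q.
\end{align*}
At $\zeta=0$ these give $(\lambda\mu)^{1/n}\le n$ and $(\Lambda\mu)^{1/n}\ge3/(4nr_0^2)$. The volume bounds follow from (\ref{eq:frame}).
\end{proof}

\subsection{Shrinking of the Balanced Sections}\label{sec:shrink}

\begin{lemma}\label{lem:shrink}
There are universal $\delta,\beta\in(0,1)$ such that, for every admissible pair $(x,h)$,
\begin{align}\label{eq:shrink}
(1+\delta)I_{h/2}(x)\subset I_h(x),\qquad I_{th}(x)\subset2t^\beta I_h(x)\quad(0<t\le1).
\end{align}
\end{lemma}

\begin{proof}
Let $\zeta^0\in\D^n$ satisfy $w(\zeta^0)\le1/2$. Suppose that $w(\zeta^1)\ge1$ at a point with $d=|\zeta^1-\zeta^0|\le1$. We show that $d$ has a universal lower bound.

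Separate $\zeta^1$ from the open convex set $\{w<1\}$. This gives unitary coordinates $\eta=(\eta_1,\eta')$ centered at $\zeta^1$ such that $L=\Re\eta_1$ is positive on $\{w<1\}$. In particular $0<L(\zeta^0)\le d$. On $Q'=Q\cap\{L>0\}$, where $|\eta|$ is universally bounded, consider
\begin{align*}
b=L^\gamma(|\eta'|^2-K),\qquad\gamma=\frac1{2n}.
\end{align*}
For $k,l\ge2$ we have
\begin{align*}
b_{1\overline1}=\tfrac{\gamma(1-\gamma)}4L^{\gamma-2}(K-|\eta'|^2),\qquad
b_{1\overline k}=\tfrac\gamma2L^{\gamma-1}\eta_k,\qquad
b_{k\overline l}=L^\gamma\delta_{kl}.
\end{align*}
Taking the Schur complement of the last block gives
\begin{align*}
\det(b_{\ijbar})=\tfrac\gamma4L^{-3/2}\big((1-\gamma)K-|\eta'|^2\big).
\end{align*}
By Lemma \ref{lem:volume} we can choose a universal $K$ for which $b$ is psh, $b\le0$ and $\MA(b)\ge\MA(\psi)$ in $Q'$.

We have $\psi\ge1$ on $\partial Q'$, by (\ref{eq:psi}) and because $w\ge1$ where $L=0$. So (P1) gives $1+b\le\psi$ in $Q'$. At $\zeta^0$ this yields $1-Kd^\gamma\le3/4$. Hence $w<1$ on a ball of universal radius $d_0\le1$ about $\zeta^0$.

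Every point of $T^{-1}I_{h/2}(x)$ can serve as $\zeta^0$ and has norm less than $\sqrt n$. Since this set is circular, the first inclusion holds with $\delta=d_0/(2\sqrt n)$. Iterating it gives the second, with $\beta=\log_2(1+\delta)$.
\end{proof}

The next lemma moves the center. Put $R_1=14nR_0$, and write $I^w_t(y)$ for the balanced sections of $w$.

\begin{lemma}\label{lem:nearby}
Let $(x,h)$ be $R_1$-admissible, with normalized function $w$. For every $y\in B_\rho$ and $0<t\le1$, the pair $(y,t)$ is admissible for $w$, and $I^w_t(y)\subset B_{Ct^\beta}$. Every frame $T_{y,t}$ of this pair satisfies
\begin{align}\label{eq:nearby}
|\det T_{y,t}|^2\ge ct^n,\qquad T_{y,t}\overline Q\subset B_{C_1t^\beta},
\end{align}
with a universal $C_1\ge1$.
\end{lemma}

\begin{proof}
If $a=\Re\zeta_j\ge1$, then $w(\zeta)\ge a\,w(\zeta/a)\ge a$. So $w\ge(\Re\zeta_j-1)_+$ everywhere. Let $\xi\in I^w_1(y)$. A real linear function has mean zero on circles about the origin, so for each $j$
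\begin{align*}
2>w(y)+1>\frac1{2\pi}\int_0^{2\pi}w(y+e^{i\theta}\xi)\,d\theta
\ge\frac1{2\pi}\int_0^{2\pi}\big(\Re(e^{i\theta}\xi_j)-2\big)_+d\theta\ge\frac{|\xi_j|}\pi-2.
\end{align*}
Thus $I^w_1(y)\subset B_{13\sqrt n}$. As $w$ is defined on $B_{14\sqrt nR_0}$, the pair $(y,1)$ is admissible. Now apply Lemmas \ref{lem:volume} and \ref{lem:shrink} to $w$, and note that $T_{y,t}\overline Q\subset R_0I^w_t(y)$.
\end{proof}

\subsection{A Density Estimate}\label{sec:density}

\begin{lemma}\label{lem:density}
Let $w$ be the normalized function of an admissible pair, and assume that $\MA(w)$ is a constant $a$. Let $v$ be continuous and psh near $\overline Q$, with $\MA(v)\ge a$. If $V=v-w$ satisfies $0\le V\le2V(0)$ on $\overline Q$, then
\begin{align}
\int_QV\ge cV(0).
\end{align}
\end{lemma}

\begin{proof}
We may assume that $m=V(0)>0$. Put $\kappa=3m/2$ and $G=V-\kappa\psi$. By (\ref{eq:psi}), $G(0)>5m/8$, and $G\le m/2$ on $\partial Q$. So the open set
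\begin{align*}
E=\{\zeta\in Q:G(\zeta)>m/2\}
\end{align*}
contains $0$, and $G\le m/2$ on $\partial E$. Also $V\ge m/2$ on $\overline E$. It suffices to show that $|\overline E|\ge c$.

Choose a continuous function $0\le g\le1$ with $g=1$ on $\overline E$ and $\int g\le2|\overline E|$. Solve $\MA(\phi)=ag$ in $B_{R_0\rho}$ with zero boundary values. Then $\phi\le0$. By (P3) and Lemma \ref{lem:volume}, $\|\phi\|_{L^\infty}\le C|\overline E|^{1/(2n)}$.

In $E$, (P2) gives
\begin{align*}
\MA(v+\kappa\phi)\ge(1+\kappa)^na=\MA\big((1+\kappa)w+\kappa\chi\big)=\MA(w+\kappa\psi).
\end{align*}
On $\partial E$ we have $v+\kappa\phi\le w+\kappa\psi+m/2$. By (P1) the same inequality holds in $E$. At the origin it reads $G(0)+\kappa\phi(0)\le m/2$. Hence $-\phi(0)\ge1/12$, and $|\overline E|\ge c$.
\end{proof}

\subsection{Proving the Result Using Second Differences}\label{sec:conclude}

\begin{proof}[Proof of Theorem \ref{thm:estimate}]
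Let $w$ be the normalized function of $(x,h)$. Then $\MA(w)$ is a constant $a\in[c,C]$. For $|\xi|<\rho/8$ put
\begin{align}
v(\zeta)=\tfrac12\big(w(\zeta+\xi)+w(\zeta-\xi)\big),\qquad V=v-w.
\end{align}
Convexity gives $V\ge0$, and (P2) gives $\MA(v)\ge a$.

{\bf (i) An integral bound.} Let $r=\rho/2$. Take a smooth $\varphi\ge0$ which equals $1$ on $B_r$ and is supported in $B_{3\rho/4}$. Since $0\le w\le1$ on $B_\rho$,
\begin{align}\label{eq:L1}
\int_{B_r}V\le\int\varphi V=\int w\,\Big(\tfrac12\varphi(\cdot+\xi)+\tfrac12\varphi(\cdot-\xi)-\varphi\Big)\le C|\xi|^2.
\end{align}

{\bf (ii) A pointwise bound.} Let $N=n/\beta$ and $\vartheta=1-2^{-1/N}$. Choose $y\in B_r$ at which $(r-|y|)^NV(y)$ is maximal, and put $d=r-|y|$. On $y+B_{\vartheta d}$ we then have $V\le(1-\vartheta)^{-N}V(y)=2V(y)$.

Take $t=(\vartheta d/C_1)^{1/\beta}\le1$. By (\ref{eq:nearby}), $y+T_{y,t}\overline Q\subset y+B_{\vartheta d}\subset B_r$. Normalize $w$ at $(y,t)$. Transform $v$ by the same change of variables, subtracting the same affine function and dividing by $t$. Lemma \ref{lem:density} applies to these two functions and gives
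\begin{align*}
\int_{B_r}V\ge c|\det T_{y,t}|^2V(y)\ge ct^nV(y)\ge cd^NV(y)\ge c\sup_{B_{r/2}}V.
\end{align*}
Together with (\ref{eq:L1}), this shows that $0\le V\le C|\xi|^2$ on $B_{\rho/4}$. Therefore $w\in C^{1,1}(B_{\rho/4})$, with $0\le D^2w\le C$.

{\bf (iii) Higher regularity.} Now $\det(w_{\ijbar})=a$ almost everywhere, so the eigenvalues of $(w_{\ijbar})$ lie in a universal interval $[K^{-1},K]$. As in \cite{W12}, $w$ therefore solves
\begin{align*}
\min\Big\{\tfrac1n\operatorname{tr}\big(H(w_{\ijbar})\big):H=H^*,\ \det H=1,\ K^{-2}\le H\le K^2\Big\}=a^{1/n}
\end{align*}
almost everywhere. Being $C^{1,1}$, it is also a viscosity solution. This equation is concave and uniformly elliptic. The Evans-Krylov theorem \cite[Theorem 6.6]{CC95} gives a universal $\alpha_0>0$ with
\begin{align}\label{eq:EK}
\|w\|_{C^{2,\alpha_0}(B_{\rho/8})}\le C,
\end{align}
and $w$ is smooth there by Schauder theory.

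Finally, if $\xi\in\partial I_h(x)$, then $\zeta=T^{-1}\xi$ satisfies $\rho\le|\zeta|\le\sqrt n$. Since $u_{\ijbar}(x)\xi^i\overline{\xi^j}=h\,w_{\ijbar}(0)\zeta^i\overline{\zeta^j}$, we obtain (\ref{eq:estimate}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Liouville}]
Every pair is $R_1$-admissible, so $u$ is smooth. After a complex linear change of determinant one, $(u_{\ijbar}(0))$ is the identity. By (\ref{eq:estimate}), $B_{c\sqrt h}\subset I_h(0)\subset B_{C\sqrt h}$ for all $h>0$. So the frames of $(0,h)$ satisfy $\|T\|\le C\sqrt h$ and $\|T^{-1}\|\le C/\sqrt h$. In the original variables, (\ref{eq:EK}) gives
\begin{align*}
|D^2u(z)-D^2u(0)|\le C\big(|z|/\sqrt h\big)^{\alpha_0}\qquad\text{for }|z|<c\sqrt h.
\end{align*}
Letting $h\to\infty$ shows that $D^2u$ is constant.
\end{proof}

\section{Proof of the Regularity Theorem}

We first describe $\Sigma$. We then blow up at points outside $\Sigma$ and use the properties of entire solutions. The following observation will be used several times. If $u$ is affine on a convex set, then a supporting function at a relative interior point agrees with $u$ on the whole set.

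\subsection{The Singular Set}\label{sec:singular}

\begin{proof}[Proof of Theorem \ref{thm:regularity} (i)]
Let $x\notin\Sigma$. We claim that the diameter of $I_h(x)$ tends to $0$ as $h\to0$. Otherwise there are $h_m\to0$ and $\xi_m\in I_{h_m}(x)$ with $|\xi_m|$ equal to a fixed small number. A limit $\xi$ of the $\xi_m$ satisfies $u_x(\tau\xi)=0$ for $|\tau|\le1$, contrary to $x\notin\Sigma$.

Hence, for any $R$, the pair $(x,h)$ is $R$-admissible once $h$ is small. By Lemma \ref{lem:nearby}, the balanced sections centered at points near $x$ also shrink to $\{0\}$, uniformly in the center. At a point of $\Sigma$, all balanced sections contain a fixed disc. So $\Sigma$ is closed in $\Omega$.

If $u$ has a second order expansion at $x$, then $t^{-2}u_x(t\zeta)$ converges locally uniformly to a quadratic form $q$. By (P2), $\MA(q)\ge\lambda$. So $q$ cannot vanish on a complex line, and $x\notin\Sigma$. Alexandrov's theorem on twice differentiability now shows that $|\Sigma|=0$.
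\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regularity} (iv)]
Let $k\ge1$ and write $z=(z',z'')\in\C^{n-k}\times\C^k$. We may assume that $u\ge0$ and that $u(0,z'')=0$ for small $z''$. The functions $u_t=t^{-1}u(tz',z'')$ satisfy $\MA(u_t)\ge\lambda t^{n-2k}$. As $t\downarrow0$, they converge locally uniformly to the directional derivative of $u$ at $(0,z'')$ in the direction $(z',0)$.

By the observation above, all these points $(0,z'')$ have the same subgradients. So the limit does not depend on $z''$, and its Monge-Amp\`ere measure vanishes. By (P2) we must have $n-2k>0$. In particular $\Sigma=\emptyset$ if $n\le2$. The strictly convex case is immediate from the definition of $\Sigma$.

Finally, let $\Omega$ be bounded. Subtracting an affine function, assume that $u=0$ on $\partial\Omega$, so that $u<0$ in $\Omega$. Suppose that $x\in\Sigma$. Let $\ell$ be a supporting function at $x$, and let $Z=\{y\in\overline\Omega:u(y)=\ell(y)\}$. This compact convex set contains a complex disc, so its relative interior lies in $\Sigma$. Since $\Sigma$ is closed, $Z\cap\Omega\subset\Sigma$.

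Thus every point of $Z\cap\Omega$ is the center of a disc on which $u$ is affine, and that disc lies in $Z$. So all extreme points of $Z$ lie on $\partial\Omega$, where $\ell=u=0$. It follows that $u(x)=\ell(x)=0$, a contradiction.
\end{proof}

\subsection{H\"older Continuity of the Gradient}

\begin{lemma}\label{lem:compact}
Let $w_m$ be the normalized functions of $R^{(m)}$-admissible pairs, for convex solutions of (\ref{eq:MA}) with the same ratio $\Lambda/\lambda$. If $R^{(m)}\to\infty$, then a subsequence converges locally uniformly on $\C^n$ to a convex function $W$ with $W\ge0=W(0)$ and $c\le\MA(W)\le C$.
\end{lemma}

\begin{proof}
If $(x,h)$ is $2^kR_0$-admissible, then $(x,2^kh)$ is admissible, and (\ref{eq:shrink}) gives $(1+\delta)^kI_h(x)\subset I_{2^kh}(x)$. So for each $k$ and all large $m$ we have $0\le w_m<2^k$ on $B_{(1+\delta)^k\rho}$. A locally bounded sequence of convex functions has a locally uniformly convergent subsequence. The bounds on $\MA(W)$ follow from Lemma \ref{lem:volume} and (P2).
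\end{proof}

\begin{lemma}\label{lem:C1}
A convex solution of (\ref{eq:MA}) on $\Omega=\C^n$ is differentiable.
\end{lemma}

\begin{proof}
Suppose not. We may assume that $u\ge0=u(0)$ and that $u$ has a positive directional derivative at $0$ in some direction $\xi$. Then
\begin{align*}
H(\tau)=\lim_{t\downarrow0}t^{-1}u(t\tau\xi),\qquad\tau\in\C,
\end{align*}
is convex, positively homogeneous of degree one, and not linear.

Let $T_t$ and $w_t$ be a frame and the normalized function of $(0,t)$, and put $\zeta_t=T_t^{-1}(t\xi)$. Since $u$ is Lipschitz near $0$, a fixed small multiple of $t\xi$ lies in $I_t(0)$. So $\zeta_t$ is bounded as $t\to0$. Along a subsequence, $\zeta_t\to\zeta$, and $w_t\to W$ as in Lemma \ref{lem:compact}. Then $W(\tau\zeta)=H(\tau)$ for all $\tau$, and in particular $\zeta\ne0$. Replacing $\zeta$ by a nonzero multiple, we may assume that $H$ is differentiable at $\tau=1$.

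Subtract from $W$ a supporting function at $\zeta$, and call the result $U$. Then $U\ge0$, and $U$ vanishes on the ray $[0,\infty)\zeta$. A convex function on $\C^n$ which is bounded on a ray is nonincreasing in the direction of that ray. So $U(\zeta+\cdot)\le U$. For the subgradient $0$ at both centers, this gives $I^U_t(0)\subset I^U_t(\zeta)$.

By Lemma \ref{lem:volume}, these two balanced convex sets have comparable volumes. In a frame of $(0,t)$, the larger one contains $B_\rho$ and has bounded volume, so it has bounded diameter. Therefore
\begin{align}\label{eq:contra}
I^U_t(\zeta)\subset C\,I^U_t(0)\qquad\text{for all }t>0.
\end{align}

The function $\tau\mapsto U(\tau\zeta)$ is nonnegative, positively homogeneous of degree one, and not identically zero. So there is a constant $K$ such that $\tau\zeta\in I^U_t(0)$ implies $|\tau|\le Kt$. On the other hand, differentiability of $H$ at $1$ gives $U(\zeta+\tau\zeta)=o(|\tau|)$. Hence $2CKt\zeta\in I^U_t(\zeta)$ for small $t$, which contradicts (\ref{eq:contra}).
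\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:regularity} (ii)]
We claim that there are universal constants $R_2\ge R_0$ and $s\in(0,1/4)$ such that
\begin{align}\label{eq:improve}
2s\,I_h(x)\subset I_{sh}(x)\qquad\text{for every $R_2$-admissible pair }(x,h).
\end{align}
Otherwise there are normalized functions $w_m$ as in Lemma \ref{lem:compact}, numbers $s_m\to0$, and points $\zeta_m\in\D^n$ with $w_m(2s_m\zeta_m)\ge s_m$. By convexity, $w_m(t\zeta_m)\ge t/2$ for $2s_m\le t\le1$. In the limit, $W(t\zeta)\ge t/2$ for $0\le t\le1$, while $W\ge0=W(0)$. This contradicts Lemma \ref{lem:C1}.

Let $x\notin\Sigma$. By the proof of (i), there is $h>0$ such that $(y,h)$ is $R_2$-admissible for all $y$ near $x$. Since $u$ is locally Lipschitz, the sets $I_h(y)$ contain a fixed ball $B_r$. Iterating (\ref{eq:improve}) gives $0\le u_y<s^kh$ on $B_{(2s)^kr}$ for all $k\ge0$.

Define $\sigma\in(0,1)$ by $(2s)^{1+\sigma}=s$. Then $0\le u_y(\xi)\le K|\xi|^{1+\sigma}$ for $|\xi|<r$, with $K$ independent of $y$. This implies that $u$ is $C^{1,\sigma}$ near $x$.
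\end{proof}

\subsection{Proving the Schauder Regularity Using the Liouville Theorem}

\begin{proof}[Proof of Theorem \ref{thm:regularity} (iii)]
Let $x\notin\Sigma$, and let $T_h$ and $w_h$ be a frame and the normalized function of $(x,h)$. By the proof of (i), $\|T_h\|\to0$ as $h\to0$, and Lemma \ref{lem:compact} applies. Along a subsequence, $w_h\to W$, and the densities $h^{-n}|\det T_h|^2f(x+T_h\zeta)$ converge in $C^\alpha_{\rm loc}(\C^n)$ to a positive constant.

By Theorem \ref{thm:Liouville}, $W$ is a quadratic polynomial with positive definite complex Hessian. After a fixed complex linear change, $W$ is the sum of $|\zeta|^2$ and a pluriharmonic polynomial. Subtract this polynomial from $w_h$. For small $h$ in the subsequence, the result satisfies the hypotheses of Lemma \ref{lem:perturb}. So $u$ is $C^{2,\alpha}$ near $x$.
\end{proof}

\appendix
\section{Linear Algebra Lemma}

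The following lemma provides the frames. The proof is Auerbach's choice of a basis of maximal determinant.

\begin{lemma}\label{lem:frame}
Let $S\subset\C^n$ be an open convex set containing $0$, and assume that $I=\bigcap_\theta e^{i\theta}S$ is bounded. Then there is $T\in GL(n,\C)$ such that $B_\rho\subset T^{-1}I\subset\D^n$ and $T^{-1}S\subset\{\Re\zeta_j<1\text{ for all }j\}$.
\end{lemma}

\begin{proof}
Let $S^\circ$ be the set of complex linear functionals $\ell$ with $\Re\ell<1$ on $S$. Since $S$ is an open neighborhood of $0$, the set $S^\circ$ is compact. By separation,
\begin{align*}
S=\{\xi:\Re\ell(\xi)<1\text{ for all }\ell\in S^\circ\}.
\end{align*}
The common kernel of $S^\circ$ lies in $I$, so $S^\circ$ spans the dual space.

Choose $\ell_1,\dots,\ell_n\in S^\circ$ maximizing $|\det(\ell_1,\dots,\ell_n)|$, and let $T$ be the inverse of the map $(\ell_1,\dots,\ell_n)$. Then $\Re\zeta_j<1$ on $T^{-1}S$, and hence $T^{-1}I\subset\D^n$. By Cramer's rule and maximality, every $\ell\in S^\circ$ equals $\sum a_j\ell_j$ with $|a_j|\le1$. So $|\ell(T\zeta)|\le\sum|\zeta_j|<1$ for $\zeta\in B_\rho$. This gives $TB_\rho\subset I$.
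\end{proof}

\section{Perturbation Lemma}

Continuous psh solutions of $\MA(v)=1$ are viscosity solutions \cite{EGZ11}. Savin's small perturbation theorem \cite[Theorem 1.1]{S07}, followed by Schauder estimates, therefore gives dimensional constants $\varepsilon_*$ and $C_*$ with the following property.

\begin{enumerate}
\item[(S)] Let $P$ be a real quadratic polynomial with $\det(P_{\ijbar})=1$ and $\frac12\le(P_{\ijbar})\le2$. Let $v\in C(\overline B_1)$ be psh, with $\MA(v)=1$ and $\|v-P\|_{L^\infty(B_1)}\le\varepsilon_*$. Then $\|v-P\|_{C^3(B_{1/4})}\le C_*\|v-P\|_{L^\infty(B_1)}$.
\end{enumerate}

The passage to a H\"older right-hand side is the standard iteration of \cite[Chapter 8]{CC95}. We include it for completeness.

\begin{lemma}\label{lem:perturb}
For $0<\alpha<1$ there is $\varepsilon=\varepsilon(n,\alpha)>0$ with the following property. If $w\in C(\overline B_2)$ is psh, $\MA(w)=g$, $\|w-|z|^2\|_{L^\infty(B_2)}\le\varepsilon$ and $\|g-1\|_{C^\alpha(\overline B_2)}\le\varepsilon$, then $w\in C^{2,\alpha}(B_1)$.
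\end{lemma}

\begin{proof}
Fix $r\le1/4$ with $C_*r^3\le\frac12r^{2+\alpha}$, and fix a small $\varepsilon_0\le\varepsilon_*$. For $y\in B_1$ put $w_0=g(y)^{-1/n}w(y+\cdot)$, $g_0=\MA(w_0)$ and $P_0=|y+\cdot|^2$. If $\varepsilon$ is small, then on $B_1$
\begin{align*}
|w_0-P_0|\le\varepsilon_0,\qquad|g_0^{1/n}-1|\le\tfrac12r^{2+\alpha}\varepsilon_0|z|^\alpha.
\end{align*}
Put $\varepsilon_k=\varepsilon_0r^{k\alpha}$. We construct quadratic polynomials $P_k$, with complex Hessian of determinant one, such that
\begin{align}\label{eq:iteration}
|w_0-P_k|\le\varepsilon_kr^{2k}\text{ on }B_{r^k},\qquad|D^2P_{k+1}-D^2P_k|\le C_*\varepsilon_k.
\end{align}
For small $\varepsilon_0$, the second inequality keeps all the complex Hessians between $\frac12$ and $2$.

Given $P_k$, let $\widetilde w=r^{-2k}w_0(r^k\cdot)$ and $\widetilde P=r^{-2k}P_k(r^k\cdot)$. Solve $\MA(v)=1$ in $B_1$ with $v=\widetilde w$ on $\partial B_1$. By (P1), $|v-\widetilde P|\le\varepsilon_k$. Let $e=\frac12r^{2+\alpha}\varepsilon_k$. By (P1) and (P2),
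\begin{align*}
v+e(|z|^2-1)\le\widetilde w,\qquad\widetilde w+e(|z|^2-1)\le v,
\end{align*}
so $|v-\widetilde w|\le e$. Let $P'$ be the second order Taylor polynomial of $v$ at $0$. Its complex Hessian has determinant one. By (S), $|D^2P'-D^2\widetilde P|\le C_*\varepsilon_k$, and on $B_r$
\begin{align*}
|\widetilde w-P'|\le e+C_*r^3\varepsilon_k\le r^{2+\alpha}\varepsilon_k.
\end{align*}
So $P_{k+1}=r^{2k}P'(r^{-k}\cdot)$ continues the induction.

By (\ref{eq:iteration}), the $P_k$ converge to a polynomial $P$ with $|w_0-P|\le K|z|^{2+\alpha}$ on $B_1$, where $K$ does not depend on $y$. Hence $w\in C^{2,\alpha}(B_1)$.
\end{proof}

\end{document}
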